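\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\eps{\epsilon}
\def\reals{\mathbb R}
\def\conv{{\sf conv}}
\def\dep{{\sf depth}}
\def\core{{\sf core}}
\def\C{{\cal C}}
\def\G{{\cal G}}
\def\E{{\cal E}}
\def\Ex{\mathbb E}

\begin{document}
\title{The Exponent of Weak Epsilon-Nets for Integer Point Sets\\ in Four and Five Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every set of points in $\reals^5$ with $b$-bit integer coordinates has a weak $\eps$-net of size $b^{O(1)}/\eps^{2+\gamma}$ with respect to convex sets, for any fixed $\gamma>0$. The exponent $2$ is optimal already in $\reals^4$. Thus, for $2\log(1/\eps)\le b\le\eps^{-o(1)}$, the worst-case size is $\eps^{-2+o(1)}$ in dimensions four and five. The earlier bounds placed this exponent between $3/2$ and $3.48$ in $\reals^4$, and between $3/2$ and $4.437$ in $\reals^5$. In the plane we obtain the optimal exponent $1$ in the same range of $b$.
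\end{abstract}

\section{Introduction}

\paragraph{Weak $\eps$-nets for convex sets.}
Let $P$ be a set of $n$ points in $\reals^d$. A convex set is \emph{$\eps$-heavy} if it contains at least $\eps n$ points of $P$, and a \emph{weak $\eps$-net} is a point set that meets every $\eps$-heavy convex set. For ranges of bounded VC-dimension, a random sample of $O(\frac1\eps\log\frac1\eps)$ points of $P$ is a net \cite{HW}. Convex sets have unbounded VC-dimension, and their nets must use points outside $P$. Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK} showed that a number of points depending only on $\eps$ and $d$ suffices. We denote the least such number by $f_d(\eps)$. It governs the passage from fractional to integral transversals in the $(p,q)$-theorem \cite{AK}, and finding its order of growth is a central problem of the area \cite{AKMM}.

\paragraph{Upper and lower bounds.}
The classical bounds are $f_2(\eps)=O(\eps^{-2})$ \cite{ABFK} and, up to logarithmic factors, $f_d(\eps)=O(\eps^{-d})$ \cite{CEGGSW,MW}. Rubin \cite{Rubin} reduced the planar exponent to $3/2+\gamma$ and conjectured that the true exponent is $1$ in every dimension. He later obtained the exponents $2.558$, $3.48$ and $4.437$ for $d=3,4,5$ \cite{Rubin2}.

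For a long time the best lower bound was $\Omega(\frac1\eps\log^{d-1}\frac1\eps)$, due to Bukh, Matou\v sek and Nivasch \cite{BMN}. Recently Bhore, Browne and Zheng \cite{BBZ} disproved the conjecture for $d\ge3$. Their exponent is $3/2$ for $3\le d\le6$, reaches $2$ at $d=7$, and grows like $\sqrt{d/2}$. After scaling, their point sets have integer coordinates with $O(\log\frac1\eps)$ bits. Even for such sets, these results leave a polynomial gap in every dimension $d\ge3$.

\paragraph{Our result and organization.}
Let $f_d(\eps,b)$ be the least number of points that suffices for a weak $\eps$-net of every $P\subseteq\mathbb Z^d\cap[-2^b,2^b]^d$. Logarithms are binary.

\begin{theorem}\label{main}
For every $\gamma>0$ there is a constant $C$ such that, for all $0<\eps<1$ and $b\ge2$,
\[
f_4(\eps,b)\le f_5(\eps,b)\le \frac{b^C}{\eps^{2+\gamma}}
\qquad\text{and}\qquad
f_2(\eps,b)\le\frac{b^C}{\eps^{1+\gamma}}.
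\]
Conversely, $f_4(\eps,b)=\Omega(1/\eps^2)$ whenever $b\ge2\log(1/\eps)$.
\end{theorem}

The theorem determines the exponent in dimensions $2$, $4$ and $5$ for coordinates as large as $\exp(\eps^{-o(1)})$. Some dependence on $b$ remains, so we do not improve the upper bounds on $f_d(\eps)$ for arbitrary real coordinates. For those we get the following approximate statement.

\begin{corollary}\label{approx}
Let $P\subset[0,1]^5$ be any finite set, and let $0<\rho\le\eps\le1/2$. There is a set of $O(\eps^{-2-\gamma}\log^C(1/\rho))$ points that comes within distance $\rho$ of every $\eps$-heavy convex set. Here $C$ depends only on $\gamma$.
\end{corollary}

Section~\ref{prelim} describes the approach and collects the tools. Section~\ref{proof} proves Theorem~\ref{main}. Section~\ref{concl} discusses the limits of the argument.

\section{Preliminaries}\label{prelim}

\subsection{Proof outline}

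By linear programming duality, it is enough to take a random heavy set and find one point that is deep inside it with probability about $\eps^2$.

\paragraph{Chords.}
The planar constructions of \cite{ABFK,Rubin} rest on the fact that a heavy set contains an $\eps^2$ fraction of the pairs of points. We also place net points near the chords that join such pairs. Project $\reals^5$ vertically to $\reals^4$. If a chord of a heavy set passes deep through the projection of that set, then a vertical shift of one of its points is deep in the set itself. It suffices to try $b^{O(1)}$ points and shifts.

\paragraph{Slices.}
In $\reals^4$ all chords may be edges of the convex hull, as on the moment curve. We therefore take chords from a \emph{slice}, by which we mean the intersection of two of the random sets. We first split the sets into pieces so as to maximize a weighted count of $4$-cycles. After that, no partition of a piece into small parts keeps the two ends of a random chord together.

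The main geometric step shows that such a partition would exist if slices lay in small caps of the projected pieces. Hence they do not. If the chords of a slice are nevertheless shallow, then the slice winds through both of its pieces like a moment curve. The two pieces then overlap over a large region, and the vertically thinner one supplies a point that is deep in the other.

\subsection{The framework}\label{frame}

We fix a small $\eta>0$, on which all implicit constants may depend. A rational number or point is \emph{short} if it has $O(b)$ bits. We write $\pi$ for the projection that forgets the last coordinate, and $e$ for the vertical unit vector.

\paragraph{General position.}
We may assume that both $P$ and $\pi(P)$ are in general position. Indeed, replace the $i$-th point $p_i$ by $p_i+(i,i^2,\dots,i^d)/T$, where $T=2^{Ab}$ and $A$ is a large constant. Since $n\le2^{O(b)}$, Vandermonde's identity shows that the relevant determinants are nonzero. After scaling by $T$, the coordinates are short integers.

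The convex hull of each subset of the original $P$ is defined by inequalities with short integer coefficients. An infeasible system of such inequalities has a Farkas certificate with at most $d+1$ short multipliers, so every point violates one of them by $2^{-O(b)}$. Hence, for large $A$, hulls whose perturbed versions have a common point also have a common point. A net for the perturbed set thus gives a net of the same size for $P$. This argument also applies to multisets of $2^{O(b)}$ points.

\paragraph{Depth.}
For a finite multiset $X$, let $\dep_X(z)$ be the least number of its points in a closed halfspace containing $z$. Put $\core_t(X)=\{z:\dep_X(z)\ge t\}$. This is the intersection of the hulls obtained by deleting fewer than $t$ points. It is therefore a polytope, and it has short vertices if the points of $X$ are short. By the centerpoint theorem \cite{Mat}, it is nonempty for $t=|X|/(d+1)$.

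Put $k_0=\lceil\eps n\rceil$. We have to pierce $\conv(K)$ for every $k_0$-element subset $K\subseteq P$.

\begin{lemma}\label{dual}
Suppose that for every distribution $\nu$ on these subsets there is a point $z$ with $\Ex_{K\sim\nu}\,\dep_K(z)\ge\beta k_0$. Then $P$ has a weak $\eps$-net of size $O(\beta^{-1}\log^5(2/\beta))$.
\end{lemma}

\begin{proof}
As in \cite{AK}, the minimax theorem gives a finitely supported distribution $\mu$ on points with $\Ex_{z\sim\mu}\dep_K(z)\ge\beta k_0$ for all $K$. Let $I=\log(8/\beta)$. For each $K$ there is a power of two $t\in[\beta/4,1]$ with $\mu(\core_{tk_0}(K))=\Omega(\beta/(tI))$. This core lies in the hull of a $t$-net of $K$ for halfspaces, which has $O(I/t)$ points.

Polytopes with $v$ vertices have VC-dimension $O(v\log v)$ in fixed dimension \cite{Kup}. By the $\eps$-net theorem \cite{HW} applied to $\mu$, all the hulls with a given $t$ are pierced by $O\big(\frac{I^2}{t}\cdot\frac{tI}{\beta}\cdot I\big)$ points. There are $O(I)$ values of $t$.
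\end{proof}

\subsection{Geometric essentials}

\paragraph{Caps.}
The first lemma is a weak form of Matou\v sek's shallow cuttings \cite{Shallow}.

\begin{lemma}\label{caps}
Let $X\subset\reals^d$ be in general position, where $d\le5$, and let $1\le k\le|X|/20$. There is a family $\C$ of $(|X|/k)^{O(1)}$ affine functions with the following properties. Each $h\in\C$ vanishes on a hyperplane spanned by $X$ and is negative at no more than $3k$ points of $X$. Every closed halfspace with at most $k$ points of $X$ is covered by the \emph{caps} $\{h<0\}$, $h\in\C$.
\end{lemma}

\begin{proof}
Take $Y\subseteq X$ with $10\le|Y|\le(|X|/k)^{O(1)}$ that approximates the fraction of $X$ in every halfspace up to $k/|X|$ \cite{VC}. Let $\C$ describe all open halfspaces that are bounded by a hyperplane spanned by $Y$ and contain at most $3k$ points of $X$. If $H$ contains at most $k$ points of $X$, then $\conv(Y\setminus H)$ is full-dimensional. The open halfspaces beyond its facets cover $H$. They contain no point of $Y\setminus H$, so they are caps.
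\end{proof}

\paragraph{Stretched sequences.}
The next statement goes back to Bukh, Loh and Nivasch \cite{BLN} and P\'or \cite{Por}. We include a proof.

\begin{lemma}\label{stretch}
For all $D,\ell,R$ there is an $N$ with the following property. Take $N$ vectors in a $D$-dimensional space, every $D$ of which are independent. Then there are a subsequence $v_1,\dots,v_\ell$ and linear coordinates $f_0,\dots,f_{D-1}$, all positive on it, such that each ratio $f_t/f_{t-1}$ grows by a factor of at least $R$ from $v_i$ to $v_{i+1}$.
\end{lemma}

\begin{proof}
By Ramsey's theorem we may assume that all increasing $D$-tuples have positive determinant. Fix $1\le t\le D-1$, and fix $t-1$ early vectors and $D-1-t$ late ones. For $v,v'$ between them, let $[vv']$ be the determinant of the early vectors, $v$, $v'$ and the late vectors. For four such vectors in increasing order, consider the cross-ratio $[v_1v_3][v_2v_4]/([v_1v_2][v_3v_4])$.

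Among five vectors, some four have cross-ratio at least $2$. To see this, send the fifth to infinity on the projective line, and let $g_1,g_2,g_3$ be the gaps between the others. The first four have cross-ratio greater than $(g_2+g_3)/g_3$, and the last four have cross-ratio $(g_2+g_3)/g_2$. A second application of Ramsey's theorem, to $(D+2)$-tuples, therefore makes all these cross-ratios at least $2$, for every $t$.

Let $p_1,\dots,p_{D-1}$ be the first vectors and $q_1,\dots,q_{D-1}$ the last ones. Put $f_t(v)=\det(p_1,\dots,p_t,v,q_{t+1},\dots,q_{D-1})$. Evaluating at the $p_i$ shows that these forms are independent. They are positive on the remaining vectors. From $v$ to a later $v'$, the ratio $f_t/f_{t-1}$ is multiplied by the cross-ratio of $p_t,v,v',q_t$. It remains to keep every $\lceil\log R\rceil$-th vector.
\end{proof}

\paragraph{Locating a point in a small halfspace.}
Let $(H,x)$ be a random pair, where $H$ is a halfspace and $x\in H\cap X$. A \emph{$k$-scheme} is a partition of $X$ into parts of at most $k$ points, together with a rule that assigns a part to each $H$. Its \emph{success} is the probability that $x$ lies in the part assigned to $H$.

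\begin{proposition}\label{scheme}
For every $0<\eta<1$ there is $c>0$ with the following property. Let $X\subset\reals^4$ be in general position, let $k\ge1$, and suppose that always $|H\cap X|\le k$. Then some $k$-scheme has success at least $c\min\{1,k/|X|\}^{\eta}$.
\end{proposition}

For comparison, the shallow partition theorem \cite{Shallow} gives the exponent $1/2$ in place of $\eta$. We postpone the proof to Section~\ref{schemeproof}.

\section{Proof of Theorem \ref{main}}\label{proof}

\paragraph{The roadmap.}
Section~\ref{st0} develops the vertical shift and settles the planar case. Sections~\ref{st1}--\ref{st3} verify the hypothesis of Lemma~\ref{dual} in $\reals^5$. The bound for $\reals^4$ follows by embedding it in $\reals^5$ and projecting the net back. Section~\ref{schemeproof} proves Proposition~\ref{scheme}, and Section~\ref{lower} proves the lower bound.

\subsection{Stage 0: Vertical shifts}\label{st0}

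Let $S\subseteq P$ and $k\ge1$ satisfy $20k\le|S|=O(k)$. Take the family $\C$ of Lemma~\ref{caps} for $S$, with short integer coefficients, and put
\[
Q=\{p: h(p)\ge0\text{ for all }h\in\C\}\subseteq\core_k(S).
\]
Let $\partial h$ be the coefficient of the last coordinate in $h$. It is nonzero by general position. Let $\G$ consist of the functions $|\partial h'|\,h+|\partial h|\,h'$ for $h,h'\in\C$ with $\partial h>0>\partial h'$. They do not depend on the last coordinate, and we also regard them as functions on $\reals^{d-1}$. By Fourier--Motzkin elimination, $\pi(Q)$ is the set where all of them are nonnegative. Each $g\in\G$ is negative at no more than $6k$ points of $S$. It is positive at some point of $S$, so it vanishes at no more than $d-1$ of them.

\paragraph{Classes.}
Let $J=O(1)$ bound $|\C|+|\G|$, and put $\xi=1/(100J)$. Two points of $S$ are in the same \emph{class} if every $h\in\C\cup\G$ has the same sign at both and, when nonzero, the same value of $\lfloor\log_{1+\xi}|h|\rfloor$. The number of classes is at most some $L=b^{O(1)}$.

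A class is \emph{heavy} if it has at least $k/L$ points. At most $k$ points lie in the other classes. Choose a short centerpoint of each heavy class as its \emph{representative}, and let $y(x)$ be the representative of the class of $x$. By convexity,
\begin{equation}\label{close}
|h(y(x))-h(x)|\le\xi|h(x)|\qquad\text{for all }h\in\C\cup\G.
\end{equation}
For a parameter $0<k'\le k/(6L)$, put $\hat Q=\core_{k'}(S)$. This convex set contains $Q$ and all the representatives.

Let $\Lambda$ be the set of powers of $1+\xi$ in $[2^{-Ab},2^{Ab}]$, for a large constant $A$. It has $O(b)$ elements and does not depend on $S$. For $x,x'\in S$ write $z_\lambda=(x+\lambda x')/(1+\lambda)$.

\begin{lemma}\label{shift}
Let $x,x'$ lie in heavy classes. Suppose that $\pi(z_\lambda)\in\pi(Q)$ either for $\lambda=0$, or for all $\lambda\in[\lambda_0,2\lambda_0]$ with a short $\lambda_0>0$. Then $z_\lambda+\tau e\in\hat Q$ for some $\lambda,\tau$ with $\lambda,|\tau|\in\Lambda\cup\{0\}$.
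\end{lemma}

\begin{proof}
We choose $\lambda$ so that $\pi(z_\lambda)\in\pi(Q)$ and
\begin{equation}\label{nocancel}
|h(x)+\lambda h(x')|\ge3\xi\,(|h(x)|+\lambda|h(x')|)\qquad\text{for all }h\in\C\cup\G.
\end{equation}
In the first case $\lambda=0$ works. In the second, $[\lambda_0,2\lambda_0]$ contains at least $60J$ elements of $\Lambda$, and each $h$ excludes at most $15$ of them.

Put $z=z_\lambda$ and $z'=(y(x)+\lambda y(x'))/(1+\lambda)\in\hat Q$. By (\ref{close}) and (\ref{nocancel}), $|h(z')-h(z)|\le|h(z)|/3$. So at the point $q=2z-z'$, every $h\in\C\cup\G$ has a value between $\frac23h(z)$ and $\frac43h(z)$. In particular, $\pi(q)\in\pi(Q)$.

If $z\in Q$, take $\tau=0$. Otherwise assume by symmetry that $z$ lies below $Q$. The lowest point of $Q$ above it is $z+\tau_0e$, where $\tau_0=\max_{\partial h>0}(-h(z)/\partial h)$. By (\ref{nocancel}), $2^{-O(b)}\le\tau_0\le2^{O(b)}$. The same formula shows that the lowest point of $Q$ on the vertical line through $q$ is $q+\tau_1e$ with $\tau_1\le\frac43\tau_0$. The midpoint of this point and $z'$ is $z+\frac12\tau_1e$, and it lies in $\hat Q$. Hence $z+\tau e\in\hat Q$ for all $\tau\in[\frac23\tau_0,\tau_0]$, and this interval meets $\Lambda$.
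\end{proof}

\paragraph{The planar case.}
Let $d=2$. If $k_0<20$, then $P$ itself is a small enough net. Otherwise apply the above to each set $S=K$, with $k=k_0/20$ and $k'=k/(6L)$. At most $6k$ points of $K$ project to each side of the interval $\pi(Q)$, so at least $7k$ points $x\in K$ satisfy the hypothesis of Lemma~\ref{shift} with $x'=x$ and $\lambda=0$. For any $\nu$, averaging over the $O(nb)$ points $x+\tau e$ gives one of expected depth at least $\eps k_0/b^{O(1)}$. Lemma~\ref{dual} now gives the planar bound.

\subsection{Stage 1: Splitting the heavy sets}\label{st1}

From now on $d=5$, the distribution $\nu$ is fixed, and $\eta=\min\{\gamma/10,1/4\}$. By Lemma~\ref{dual}, it suffices to find $z$ with
\begin{equation}\label{goal}
\Ex_{K\sim\nu}\,\dep_K(z)\ge b^{-O(1)}\eps^{2+8\eta}k_0.
\end{equation}

An \emph{$m$-splitting} partitions each $K$ into \emph{pieces} of at most $m$ points. A piece $S$ of $K$ has weight $w_S=\nu(K)$. Pieces of different sets $K$ count as different. The \emph{energy} of the splitting is
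\[
\E=\sum_{S,S'}w_Sw_{S'}|S\cap S'|^2=\sum_{x_1,x_2\in P}a(x_1,x_2)^2,\qquad\text{where}\quad a(x_1,x_2)=\sum_{S\ni x_1,x_2}w_S.
\]
Choose an integer $1\le m\le k_0$ and an $m$-splitting that maximize $\E/m^{2\eta}$.

Write $a(x)=a(x,x)=\Pr[x\in K]$, so that $\sum_xa(x)=k_0$. By Cauchy--Schwarz, the trivial splitting has energy at least $(\sum_xa(x)^2)^2\ge\eps^2k_0^2$. On the other hand,
\begin{equation}\label{Eupper}
\E\le m\sum_xa(x)^2\le mk_0\max_xa(x)\le mk_0.
\end{equation}
Maximality gives $mk_0\ge\E\ge\eps^2k_0^2(m/k_0)^{2\eta}$. Hence $m/k_0\ge\eps^4$, and
\begin{equation}\label{Elower}
\E\ge\eps^{2+8\eta}k_0^2.
\end{equation}
Each $x\in P$ has expected depth at least $a(x)$. So (\ref{Eupper}) and (\ref{Elower}) give (\ref{goal}) if $m\le b^{O(1)}$. We may therefore assume that $m$ exceeds any fixed power of $b$.

\paragraph{The random slice.}
Choose $(S,S')$ with probability $w_Sw_{S'}|S\cap S'|^2/\E$. Then choose $x_1,x_2,\dots$ independently and uniformly from $S\cap S'$. This experiment is symmetric in $S$ and $S'$.

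\begin{lemma}\label{expand}
Let $1\le t\le m$.
\begin{enumerate}
\item[(i)] If each piece is partitioned into parts of at most $t$ points, then $x_1,x_2$ lie in the same part of $S$ with probability at most $(t/m)^\eta$.
\item[(ii)] If each piece $S$ has a marked subset of at most $t$ points, then $x_1$ is marked in $S$ with probability at most $(t/m)^{\eta/2}$.
\item[(iii)] Let $\sigma$ be the largest fraction of $S\cap S'$ in a vertical halfspace that contains at most $t$ points of $S$. Then $\Ex\,\sigma=O((t/m)^{\eta/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The parts form a $\lfloor t\rfloor$-splitting, with its own $a'$ and $\E'$. The probability in question is $\sum aa'/\E\le\sqrt{\E'/\E}$, and maximality bounds this by $(t/m)^\eta$.

(ii) Use the marked set as one part and singletons as the others. Since $x_1,x_2$ are independent given $(S,S')$, the probability that both are marked is at least the square of the probability for $x_1$. Now apply (i).

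(iii) Let $H=H(S,S')$ attain $\sigma$. Fix $S$, condition on $x_1\in H$, and apply Proposition~\ref{scheme} to $\pi(S)$ with exponent $\eta/4$. Averaging over $S$, we find that $x_1$ lies in the part assigned to $H$ with probability at least $c(t/m)^{\eta/4}\,\Ex\,\sigma$. Both $x_1$ and $x_2$ lie there with at least the square of this probability. Again apply (i).
\end{proof}

\paragraph{Two ways to finish.}
We will take $k'=m/b^{O(1)}$. A point is \emph{deep} in a piece $S$ if it lies in $\core_{k'}(S)$.

\begin{lemma}\label{finish}
Each of the following statements implies (\ref{goal}).
\begin{enumerate}
\item[(a)] For some function $z(\cdot,\cdot)$, the point $z(x_1,x_2)$ is deep in $S$ with probability at least $b^{-O(1)}$.
\item[(b)] There are sets $Z(S)$ of $b^{O(1)}$ points such that, with probability at least $1/4$, some point of $Z(S)$ is deep in $S'$.
\end{enumerate}
\end{lemma}

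\begin{proof}
Let $W$ be the maximum, over all points $z$, of the total weight of the pieces in which $z$ is deep. The depth in $K$ is at least the sum of the depths in its pieces, so some point has expected depth at least $k'W$. Note that $\sum_Sw_S|S|^2\le mk_0$.

In case (a), summing first over $S'$ and $x_1,x_2\in S'$ bounds the probability by $mk_0W/\E$. In case (b), summing first over $S$ and $z\in Z(S)$, and using $|S\cap S'|\le|S|$, bounds it by $b^{O(1)}mk_0W/\E$. In both cases $k'W\ge b^{-O(1)}\E/k_0$, and (\ref{Elower}) applies.
\end{proof}

\subsection{Stage 2: Deep chords or curved slices}\label{st2}

Let $N_0$ be the number given by Lemma~\ref{stretch} for $(D,\ell,R)=(4,7,1000)$, and put $N=40N_0$. Our \emph{sample} is $x_1,\dots,x_N$. Let $k=\kappa m$ for a small constant $\kappa>0$, and apply Stage~0 to every piece with at least $20k$ points.

\paragraph{Good pairs and guards.}
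Take $x,x'\in S$ at which no function of $\G$ vanishes. If $\pi(x)$ or $\pi(x')$ lies in $\pi(Q)$, the pair is \emph{good}. If some $g\in\G$ is negative at both points, we call one such $g$ the \emph{guard} of the pair.

Otherwise, among the functions of $\G$ that are negative at $x$, let $g$ be one for which the zero $\lambda^-$ of $g(z_\lambda)$ is largest. Among those negative at $x'$, let $g'$ be one whose zero $\lambda^+$ is smallest. Then $\pi(z_\lambda)\in\pi(Q)$ exactly when $\lambda^-\le\lambda\le\lambda^+$. The number $\lambda^-$ is short, and
\begin{equation}\label{ratio}
\frac{\lambda^+}{\lambda^-}=\frac{g'(x)\,g(x')}{g(x)\,g'(x')}.
\end{equation}
If this ratio is at least $2$, the pair is \emph{good}. If not, $g$ and $g'$ are its \emph{guards}.

The sample is \emph{clean} for $S$ if the following conditions hold.
\begin{enumerate}
\item[(C1)] $|S|\ge20k$.
\item[(C2)] Each $x_i$ lies in a heavy class, and no function of $\G$ vanishes at $x_i$.
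\item[(C3)] No guard of a pair $x_i,x_j$ is negative at a sample point with a third index.
\end{enumerate}
For small $\kappa$, the sample is clean for $S$ with probability at least $0.95$. For (C1) and (C2) this follows from Lemma~\ref{expand}(ii), since the points to be avoided in $S$ number $O(k)$. For (C3) it follows from Lemma~\ref{expand}(iii). Indeed, a guard depends only on $S,x_i,x_j$, it cuts off at most $6k$ points of $S$, and the third point is uniform in $S\cap S'$.

Suppose that, with probability at least $0.1$, the sample is clean for $S$ and contains a good pair. Apply Lemma~\ref{shift}, and fix the most likely ordered pair of indices and the most likely $\lambda,\tau$. This gives case (a) of Lemma~\ref{finish}.

We may thus assume the opposite. Call the sample \emph{curved} in $S$ if it is clean for $S$ and has no good pair. With probability at least $0.7$, the sample is curved in both $S$ and $S'$. Define the open convex sets
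\[
\Omega_i=\{p\in\reals^4:\ 1/2<g(p)/g(x_i)<2\text{ for all }g\in\G\}.
\]
The set $\Omega_i$ contains the projections of the whole class of $x_i$ and of its representative.

\begin{lemma}\label{curved}
If the sample is curved in $S$, then no hyperplane of $\reals^4$ meets $N_0$ of the sets $\Omega_1,\dots,\Omega_N$.
\end{lemma}

\begin{proof}
Otherwise choose generic points of the hyperplane in $N_0$ of these sets. In homogeneous coordinates they span a $4$-dimensional space. Lemma~\ref{stretch} gives seven of them, which we relabel $p_1,\dots,p_7$, and coordinates $f_0,\dots,f_3$. Write $\theta_t=f_t/f_{t-1}$ and $\lambda_0=\theta_2(p_4)f_1(p_2)/f_2(p_6)$.

Consider the vector $z=p_2+\lambda p_6$, where $\lambda_0\le\lambda\le32\lambda_0$. Up to a relative error of $10^{-4}$, its coordinates $f_0,f_1$ are those of $p_2$, and its coordinates $f_2,f_3$ are those of $\lambda p_6$. Hence $\theta_t(z)$ is within a factor $100$ of $\theta_t(p_{2t})$ for $t=1,2,3$. It follows that
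\[
\frac{f_t(p_{2t+1})}{f_t(z)}\ge10\,\frac{f_u(p_{2t+1})}{f_u(z)}\qquad\text{for all distinct }t,u\in\{0,1,2,3\}.
\]
Let $\sum_t\alpha_tf_t$ be negative at $z$, and let $\alpha_tf_t(z)$ be its most negative term. The positive terms add up to less than three times the absolute value of this one. So the form is also negative at $p_{2t+1}$.

By (C3), no guard of the sample pair corresponding to $p_2,p_6$ is negative at $p_1,p_3,p_5$ or $p_7$. So the guards are nonnegative at $z$ for the whole range of $\lambda$. This is impossible for a single guard, which is negative at both $p_2$ and $p_6$. For two guards, it forces the ratio (\ref{ratio}) at $p_2,p_6$ to be at least $32$. But the ratio is less than $2$ at the sample points, and it changes by a factor of at most $16$ within the sets $\Omega_i$.
\end{proof}

\subsection{Stage 3: The thinner piece pierces the thicker one}\label{st3}

Call the sample \emph{exposed} in $S$ if some closed halfspace of $\reals^5$ contains $N_0$ sample points and fewer than $k'$ points of $S$. Sample points are counted with multiplicity.

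\begin{lemma}\label{exposed}
For a suitable $k'=m/b^{O(1)}$, the sample is both curved and exposed in $S$ with probability at most $0.1$.
\end{lemma}

\begin{proof}
Let $p$ be this probability. When the event occurs, choose a witnessing halfspace $H=\{h\le0\}$. After a perturbation we may assume that $\partial h=\pm1$. Record the classes of the sample points, the sign of $\partial h$, and the indices of $N_0$ sample points in $H$. For a given $S$ there are $b^{O(1)}$ possible records.

Run the experiment twice, independently given $S$, and mark the second run by stars. With probability at least $p^2/b^{O(1)}$, the event occurs both times with the same record. The function $h-h^*$ then does not depend on the last coordinate. If $x_i\notin H^*$ and $x_i^*\notin H$ for a recorded index $i$, this function changes sign in $\Omega_i$. By Lemma~\ref{curved}, that cannot happen for all recorded indices.

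So a sample point of one run lies in the halfspace of the other. For each $S$, mark the subset of at most $k'$ points that is most likely to contain $x_1$. Lemma~\ref{expand}(ii) then gives $p^2/b^{O(1)}\le2N(k'/m)^{\eta/2}$, and the claim follows.
\end{proof}

\paragraph{The sets $Z(S)$.}
For every $N$-tuple of representatives of $S$, form the $7N_0$-core of their projections. Take all convex combinations $u$ of at most five vertices of this core with weights proportional to elements of $\Lambda$. If the vertical line over $u$ meets $\hat Q$, divide the resulting segment into three equal parts and put the four endpoints in $Z(S)$. Thus $|Z(S)|\le b^{O(1)}$. For pieces with fewer than $20k$ points, $Z(S)$ is empty.

\paragraph{The analysis.}
With probability at least $1/2$, the sample is curved in both $S$ and $S'$ and exposed in neither. Assume this event, and write $\hat Q'=\core_{k'}(S')$. Then
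\[
F:=\core_{N_0}(x_1,\dots,x_N)\subseteq\hat Q\cap\hat Q'.
\]
Every point of depth at least $6N_0$ in the projected sample lies in $\pi(F)$. Otherwise a vertical halfspace would contain $6N_0$ sample points and miss $F$, whereas their centerpoint lies in $F$.

Let $\bar z$ be a short centerpoint of the projected sample, chosen by a rule that depends only on the sample. Its depth is at least $8N_0$. Let $w(\cdot)$ and $w'(\cdot)$ be the lengths of the vertical fibers of $\hat Q$ and $\hat Q'$. Both are nonnegative concave functions on $\pi(F)$. By symmetry, with probability at least $1/4$ our event holds together with
\[
w(\bar z)\le w'(\bar z).
\]

By Lemma~\ref{curved}, replacing each $\pi(x_i)$ by $\pi(y(x_i))$ changes the number of points in any halfspace by less than $N_0$. Hence the $7N_0$-core $B$ of the projected representatives satisfies $\bar z\in B\subseteq\pi(F)$.

Write $\bar z$ as a convex combination of affinely independent vertices of $B$, with positive weights. These weights are short. Round them up to elements of $\Lambda$ and normalize. The result is one of the points $u$ used in $Z(S)$. Each weight has changed by a factor of at most $1+\xi$, so both points $\bar z\pm2(u-\bar z)$ lie in $B$. Concavity gives $w'(u)\ge\frac12w'(\bar z)$ and $w(\bar z)\ge\frac23w(u)$. Therefore
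\[
w(u)\le3w'(u).
\]
The fibers of $\hat Q$ and $\hat Q'$ over $u$ intersect, because $u\in\pi(F)$. The second fiber thus contains one of the four points chosen on the first. This is case (b) of Lemma~\ref{finish}, and the upper bound is proved, subject to Proposition~\ref{scheme}.

\begin{proof}[Proof of Corollary~\ref{approx}]
Move the points of $P$ to the nearest nodes of a grid with spacing $\Theta(\rho)$ and $G=O(\rho^{-5})$ nodes. Replace a node that receives a fraction $\alpha$ of the points by $\lceil\alpha G/\eps\rceil$ copies. There are at most $2G/\eps$ copies in all, and the $\rho$-neighborhood of an $\eps$-heavy convex set contains at least $G$ of them. Apply the upper bound to this multiset, with $\eps/2$ and $b=O(\log(1/\rho))$.
\end{proof}

\subsection{Proof of Proposition \ref{scheme}}\label{schemeproof}

In this subsection $n=|X|$, and the constants are unrelated to those above. We may use randomized schemes, since the random choices can be fixed afterwards. We may also condition on an event of probability $p$, which costs a factor $p$ in the success. Write $H=\{h<0\}$, where $h$ is a generic affine function.

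\begin{lemma}\label{step}
There are constants $M_1,M_2\ge2$ and $0<\delta\le1/\max\{M_1,M_2\}$ such that, if always $|H\cap X|\le\delta n$, then for some $M\in\{M_1,M_2\}$ there is an $(n/M)$-scheme with success at least $M^{-\eta}$.
\end{lemma}

The proposition follows with $c=\delta/3$, by induction on $n$. If $k>\delta n$, split $X$ into at most $3/\delta$ parts and guess one at random. Otherwise apply Lemma~\ref{step}. Then apply the induction hypothesis inside each part, conditioned on that part being assigned to $H$ and containing $x$. The success is at least $M^{-\eta}c(kM/n)^\eta=c(k/n)^\eta$.

\begin{proof}[Proof of Lemma~\ref{step}]
Choose $\ell\ge4$ with $\ell^{-2/\ell}(1-1/\ell)\ge2^{-\eta/4}$. Let $N$ be given by Lemma~\ref{stretch} for dimension $5$, length $20\ell+1$ and $R=40$. We then choose $M_1$ large, $M_2$ a much larger power of two, and $\delta$ small, in this order.

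\paragraph{Step 1: Popular points.}
Call a point of $X$ \emph{popular} if it lies in $H$ with probability at least $\sqrt\delta$. There are at most $\sqrt\delta\,n$ popular points. If $x$ is popular with probability at least $1/2$, we use them as one part and are done. Otherwise we condition on $x$ not being popular.

\paragraph{Step 2: Separating points by caps.}
Apply Lemma~\ref{caps} with $k=n/(20M_1)$. We get $J\le M_1^{O(1)}$ caps, each with at most $n/M_1$ points, which cover every possible $x$. Perturb their functions to be generic, keeping the same points in each cap. Let $\C(x)$ be the set of caps that contain $x$. Condition on the most likely value of $\lfloor\log|\C(x)|\rfloor$, which costs a factor $1+\log J$.

Let $x,x'$ be independent copies given $H$, and put
\[
\vartheta=\Ex\,\frac{|\C(x)\cap\C(x')|}{|\C(x)\cup\C(x')|}.
\]
As in min-wise hashing \cite{Broder}, order the caps at random and assign each point to the first cap containing it. Uncovered points are singletons. The points $x,x'$ share a part with probability $\vartheta$, so assigning to $H$ its most likely part has success at least $\vartheta$. If $\vartheta\ge1/(6N^2)$, the overall success is $\Omega(1/\log M_1)\ge M_1^{-\eta}$, and we are done.

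Otherwise take $N$ independent copies $x_1,\dots,x_N$ given $H$, and a uniformly random cap $\{g_i<0\}$ from each $\C(x_i)$. For $i\ne j$ we have $\Pr[g_i(x_j)<0]\le3\vartheta$. So with probability at least $1/2$,
\begin{equation}\label{private}
g_j(x_j)<0<g_i(x_j)\qquad\text{for all }i\ne j.
\end{equation}

\paragraph{Step 3: Reducing to three functions.}
Assume (\ref{private}). Apply Lemma~\ref{stretch} to the $g_i$, in the $5$-dimensional space of affine functions, and relabel the subsequence. We obtain a basis $\phi_0,\dots,\phi_4$ with $g_i=\sum_t\alpha_t(i)\phi_t$. Here $\alpha_t(i)>0$, and each $\alpha_t/\alpha_{t-1}$ grows by a factor of at least $40$ at every step.

Fix an even index $j$, and write $T_t(i)=\alpha_t(i)\phi_t(x_j)$. Let $T_u(j)$ be the most negative term of $g_j(x_j)$. Every other term is then less than $4|T_u(j)|$. Since $g_{j-1}(x_j)>0$, some $t$ has $T_t(j-1)>|T_u(j-1)|/4$. We must have $t<u$, as otherwise $T_t(j)>10|T_u(j)|$. Likewise some $v>u$ has $T_v(j+1)>|T_u(j+1)|/4$.

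There are ten possible triples $t<u<v$, so $\ell$ even indices share one. For these indices define
\[
\tilde g_i=\alpha_t(i)\phi_t+9\alpha_u(i)\phi_u+\alpha_v(i)\phi_v.
\]
These functions still satisfy (\ref{private}). Indeed, $\tilde g_j(x_j)<(4-9+4)|T_u(j)|<0$. For $i\le j-2$ we have $T_t(i)>10|T_u(i)|$, and for $i\ge j+2$ we have $T_v(i)>10|T_u(i)|$, while both $T_t(i)$ and $T_v(i)$ are always positive.

The functions $\tilde g_i$ lie in the $3$-dimensional space $U$ spanned by $\phi_t,\phi_u,\phi_v$. Renumber them $1,\dots,\ell$, and define the convex \emph{columns}
\[
C_j=\{p:\tilde g_j(p)<0<\tilde g_i(p)\text{ for all }i\ne j\}.
\]
A nonzero $f\in U$ has zeros in at most two columns. To see this, suppose it has zeros in three. The evaluations at these points are linearly dependent functionals on $U$. A fourth $\tilde g_i$ is positive at all three points, so the coefficients of the dependence have mixed signs. One evaluation is therefore a nonnegative combination of the other two, contrary to the definition of the columns. Consequently:
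\begin{quote}
$(*)$\ \ If $f\in U$ is positive at some point of each column, then it is positive throughout all but two columns.
\end{quote}

The space $U$, the columns and the selected indices have a number of possible values that is bounded in terms of $J$ and $N$. Condition on (\ref{private}) and on their most likely value. We now have a random \emph{configuration} $(h;x_1,\dots,x_\ell)$, whose \emph{witnesses} satisfy $x_j\in H\cap C_j$.

\paragraph{Step 4: Ordering the halfspaces.}
Extend a basis of $U$ by two functions $\psi,\psi'$. By genericity, $h\notin U+\reals\psi$. Condition on the more likely sign of the coefficient of $\psi'$ in $h$. After rescaling, we may assume that $h\in\psi'+s\psi+U$. We call $s$ the \emph{slope} of $h$. All our conditionings together cost a factor $p>0$ that is independent of $M_2$ and $\delta$.

Consider three configurations with functions $h,h',h''$. Suppose that no witness of one lies in the halfspace of another, and that the slope of $h'$ is between the other two. Then
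\begin{equation}\label{order}
h'(x_j)<h''(x_j)\quad\text{for all but two witnesses $x_j$ of $h$.}
\end{equation}
Indeed, $f=\alpha h+(1-\alpha)h''-h'$ lies in $U$ for some $\alpha\in[0,1]$. It is positive at every witness of $h'$. By $(*)$, it is positive at all but two witnesses of $h$. At these, $h<0<h''$, and so $h'<\alpha h+(1-\alpha)h''\le h''$.

\paragraph{Step 5: Binary search.}
Put $B=M_2^2=2^T$. Divide the configurations by slope into $B$ consecutive blocks of equal probability, breaking ties at random. Choose one configuration from each block, with functions $h_1,\dots,h_B$, and an independent \emph{test} configuration. Witnesses are not popular, so any given one lies in the halfspace of another of these configurations with probability at most $B\sqrt\delta/p$. For small $\delta$, with probability at least $1/2$ there is no such incidence at all.

Take a complete binary tree with leaves $1,\dots,B$. At the node that separates leaf $u$ from leaf $u+1$, a point $x$ \emph{answers left} if $h_u(x)<h_{u+1}(x)$, and \emph{right} otherwise. Suppose that there is no incidence as above, and that the test configuration is in block $i$. By (\ref{order}), all but two of its witnesses answer left at each node $u>i$, and all but two answer right at each node $u<i-1$. Hence some witness gives at most $2+2T/\ell$ wrong answers on the path to leaf $i$.

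This is a search with lies (compare \cite{RMKWS}), which we handle by randomization. Send every point of $X$ down the tree, reversing each of its answers independently with probability $1/\ell$. Partition $X$ according to the leaf reached, and assign to $H$ the leaf of its block. A uniformly chosen witness of the test configuration reaches that leaf with probability at least
\[
\frac1{2\ell}\cdot\ell^{-2-2T/\ell}(1-1/\ell)^T\ \ge\ \frac{M_2^{-\eta/2}}{2\ell^3}.
\]
Fewer than $M_2$ leaves receive more than $n/M_2$ points. Break these into singletons. The test block is uniform and independent of the partition, so this loses at most $M_2/B=1/M_2$. The overall success is at least $p\big(M_2^{-\eta/2}/(2\ell^3)-1/M_2\big)$, which exceeds $M_2^{-\eta}$ for large $M_2$.
\end{proof}

\subsection{The lower bound}\label{lower}

We use the map $\Phi(u,v)=(u,v,u^2,uv)$ of Bhore, Browne and Zheng \cite{BBZ}, but apply it to rounded lines instead of exact ones. Assume $\eps\le1/4$, let $q=\lfloor1/(4\eps)\rfloor$, and put $P=\Phi([q]\times[2q])$, where $[q]=\{1,\dots,q\}$. All coordinates are at most $\eps^{-2}$. For $a,c\in[q]$ define the \emph{line}
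\[
L_{a,c}=\{\Phi(u,\lfloor a+cu/q\rfloor):u\in[q]\}\subseteq P.
\]

Suppose that $z\in\conv(L_{a,c})$. Then $z=\Ex\,\Phi(U,V)$ for random variables with $V=a+cU/q+Y$ and $-1<Y\le0$. The variance of $U$ is $s^2:=z_3-z_1^2$, with $0\le s\le q$. Moreover,
\[
|z_4-z_1z_2-cs^2/q|=|\mathrm{Cov}(U,Y)|\le s,\qquad -1<z_2-a-cz_1/q\le0.
\]
The first relation leaves at most $3q/\max\{s,1\}$ values of $c$ for a given $z$. The second then determines $a$.

On each line whose hull contains $z$, mark the points with $|u-z_1|\le s$. There are at most $3\max\{s,1\}$ of them per line, so $z$ causes at most $9q$ marks. Since $U$ has mean $z_1$ and variance $s^2$, every representation of $z$ as a convex combination of points of the line uses a marked point.

Given any $q^2/18$ or fewer points $z$, one of the $q^2$ lines has at most $q/2$ marks. Its unmarked points number at least $q/2\ge\eps|P|$, and their hull avoids all the given points. So every weak $\eps$-net has more than $q^2/18$ points. This completes the proof of Theorem~\ref{main}. \qed

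\section{Concluding remarks}\label{concl}

\begin{itemize}
\item The bit length enters only through the number of scales that we try, in the classes and in the list $\Lambda$. With arbitrary real coordinates, the heavy sets through one chord may have many different orders of vertical thickness, and each order needs its own shift. We do not know whether $f_4(\eps)$ and $f_5(\eps)$ are $\eps^{-2+o(1)}$ without any restriction. In the plane, Theorem~\ref{main} shows that an integer counterexample to Rubin's conjecture with a polynomial gain needs coordinates with $\eps^{-\Omega(1)}$ bits.

\item In $\reals^3$, for the same range of $b$, the exponent lies between the $3/2$ of \cite{BBZ} and the $2$ of Theorem~\ref{main}.

\item The proof stops at dimension five because Step~4 needs the affine functions modulo $U$ to form a plane, so that the halfspaces can be ordered by slope. One dimension higher, the quadratic lift turns point--line incidences into incidences with small halfspaces \cite{Erickson}, and no such order is available.

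\item The net is obtained by duality. We have not tried to construct it efficiently, or to optimize the dependence of $C$ on $\gamma$.
\end{itemize}

\end{document}
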